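# Instance optimal adaptive $C^0$ interior penalty methods for Hamilton–Jacobi–Bellman equations with Cordes coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an adaptive $C^0$ interior penalty method for Hamilton–Jacobi–Bellman and Isaacs equations with Cordes coefficients, and prove that it is instance optimal. At every step, its error is bounded by a constant times the best error attainable on any bisection mesh of comparable size. The method never coarsens, and it attains every attainable algebraic rate, even when the elements of all previous meshes are counted. The results hold in all dimensions $d\ge2$, for all polynomial degrees $p\ge2$, and for solutions that are merely in $H^2$. We also prove that the maximum and Dörfler marking strategies can converge at a strictly suboptimal algebraic rate, whatever the marking parameter.

## 1 Introduction

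This paper concerns the optimality of adaptive finite element methods for the Hamilton–Jacobi–Bellman (HJB) problem
$$
\sup_{\alpha\in\Lambda}\{A^\alpha:D^2u-f^\alpha\}=0\quad\text{a.e. in }\Omega,\qquad u=g\quad\text{on }\partial\Omega. \tag{1.1}
$$
Here $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded convex polytope, and $g\in H^2(\Omega)$. The usual hypotheses are that $\Lambda$ is a compact metric space and the data are continuous on $\overline\Omega\times\Lambda$, or that $\Lambda$ is a singleton, $A\in L^\infty$ and $f\in L^2$. The matrices $A^\alpha$ are symmetric and uniformly elliptic, and satisfy the Cordes condition
$$(d-1+\varepsilon)|A^\alpha|^2\le(\operatorname{Tr}A^\alpha)^2\quad\text{for some }\varepsilon\in(0,1].$$

Following Smears and Süli [20], put $\gamma^\alpha:=\operatorname{Tr}A^\alpha/|A^\alpha|^2$ and
$$F(x,M):=\sup_{\alpha\in\Lambda}\gamma^\alpha(x)\,\big(A^\alpha(x):M-f^\alpha(x)\big),\qquad F[v]:=F(\cdot,D^2v).$$
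With $H:=H^2(\Omega)\cap H^1_0(\Omega)$, problem (1.1) asks for $u\in g+H$ with $F[u]=0$. Since $|\gamma^\alpha A^\alpha-I|\le\kappa:=\sqrt{1-\varepsilon}<1$, we have, for symmetric $M,M'$,
$$
F(\cdot,M)\in L^2(\Omega),\qquad |F(x,M)-F(x,M')-\operatorname{Tr}(M-M')|\le\kappa|M-M'|. \tag{1.2}
$$

**Regularity:** Our only hypothesis on $F$ is (1.2), with some $\kappa<1$. Isaacs equations and measurable coefficients are therefore included. By the Miranda–Talenti estimate, $v\mapsto v-\Delta^{-1}F[v]$ is a contraction of $g+H$ in the metric $\|\Delta(v-w)\|_{L^2}$, where $\Delta^{-1}:L^2(\Omega)\to H$. Hence there is a unique solution $u\in g+H$. We assume nothing further about it.

The $C^0$ interior penalty method for (1.1) is due to Neilan and Wu [18]. For $d\in\{2,3\}$, Brenner and Kawecki [4] proved quasi-optimality on each fixed mesh and an a posteriori estimate, and proposed an adaptive method with maximum marking. Kawecki and Smears extended these estimates to a family of methods for Isaacs equations [15]. They also proved convergence of the adaptive methods [16], as Gallistl [11] and Gallistl and Süli [12] had done for conforming and mixed methods. These convergence theorems give no rate, and [16] records the analysis of rates as open. We know of no subsequent solution.

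The difficulty is that the residual $\|F[u_h]\|_{L^2(K)}$ carries no power of the mesh size, so refinement need not reduce it. The theory of optimal rates for divergence form problems relies on such a factor. See [5], and the recent results of Diening and Storn [9] on Dörfler marking and of Li [17] on maximum marking. Linear least squares methods meet the same difficulty, and Dahmen [7] treats them under additional conditions on the data.

Instance optimality is stronger than rate optimality. For Poisson's equation in two dimensions, it was obtained without coarsening by Diening, Kreuzer and Stevenson [8]; see also [14]. Feischl, Gräßle and Niederkofler [10] obtain it for the heat equation by means of coarsening.

**Contributions:** Fix an initial triangulation $\mathcal T_0$. A *partition* $\mathcal P$ is the result of finitely many bisections applied to $\mathcal T_0$, and need not be conforming. The number of these bisections is $N(\mathcal P):=\#\mathcal P-\#\mathcal T_0$. For $p\ge2$, set
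$$
E(v;\mathcal P)^2:=\sum_{K\in\mathcal P}\min_{\psi\in\mathbb P_p}\|D^2(v-\psi)\|_{L^2(K)}^2,\qquad \mathcal E_N(v):=\min_{N(\mathcal P)\le N}E(v;\mathcal P).
$$
We keep the discretisation of [4, 18], with its penalty parameter $\sigma$ and broken $H^2$ norm $\|\cdot\|_h$, and change the marking. Algorithm 2 below has a marking parameter $\theta$, an acceleration parameter $\beta$ and a solver tolerance $\lambda$. The stability threshold $\sigma_*$ is defined in (2.10).

**Theorem 1.1.** *Assume (1.2) and $\sigma>\sigma_*$. There exist $\beta_*>1$ and $\lambda_*>0$ such that, for all $\theta\in(0,1]$, $\beta\in[0,\beta_*]$ and $\lambda\in[0,\lambda_*]$, the meshes $\mathcal T_n$ and approximations $u_n$ of Algorithm 2 satisfy*
$$
\|u-u_n\|_h\le C\,\mathcal E_N(u)\qquad\text{whenever }N\le c\,N(\mathcal T_n). \tag{1.3}
$$
*If in addition $\beta>1$, and $M_s:=\sup_N(N+1)^s\mathcal E_N(u)$ is finite for some $s>0$, then*
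$$
\|u-u_n\|_h\le C'M_s\Big(\sum_{k=0}^n\#\mathcal T_k\Big)^{-s}. \tag{1.4}
$$
*The numbers $\beta_*,\lambda_*$ depend only on $\mathcal T_0,p,\kappa,\sigma$. The positive constants $c,C$ also depend on $\theta$, and $C'$ also on $\theta,\beta,s$.*

In particular, with exact solves and $\beta\le1$, estimate (1.3) requires no smallness of any adaptivity parameter. For inhomogeneous boundary data, the estimator contains local minimisation problems near $\partial\Omega$. These can be replaced by an explicit term, at the price of including the approximation error of $g$ in the bounds. We treat both versions together.

There are two main ingredients. Theorem 3.2 shows that the residual is correlated, as a function on $\Omega$, with the best approximation error. Algorithm 1 lets each simplex accumulate its indicators over the adaptive steps. This second idea is inspired by the modified error functionals of Binev and DeVore [3] and Binev [1] for the tree approximation of a known function.

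Theorem 6.1 shows that a change of marking is needed: both (1.3) and rate optimality fail for the maximum strategy of [4], and for Dörfler's strategy.

**Mesh assumptions:** We use newest vertex bisection, in its $d$-dimensional form, and assume that $\mathcal T_0$ satisfies the matching condition of [21]. A *mesh* is a conforming partition. A *refinement call* bisects one simplex of a mesh and passes to the coarsest conforming refinement. We use the following facts from [2, 21].

- **(B1)** All simplices generated by bisection are uniformly shape regular.
- **(B2)** A mesh $\mathcal T$ obtained from $\mathcal T_0$ by $m$ refinement calls has $N(\mathcal T)\lesssim m$.
- **(B3)** Each simplex $K'$ created in the call for $K$ satisfies $\operatorname{gen}K'\le\operatorname{gen}K+1$ and $\operatorname{dist}(K,K')\lesssim2^{-(\operatorname{gen}K')/d}$, where $\operatorname{gen}$ denotes the generation.

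Unless stated otherwise, constants hidden in $\lesssim$ and $\simeq$ depend only on $\mathcal T_0,p,\kappa,\sigma$. All integrals are assumed to be evaluated exactly.

Section 2 treats the discrete problem in arbitrary dimension, and Section 3 contains the error estimates. In Section 4 we define the adaptive method and prove Theorem 1.1. Section 5 applies it to the Monge–Ampère equation. Section 6 gives the counterexample, and Section 7 concludes.

## 2 The Discrete Problem

Let $\mathcal T_h$ be a mesh, with closed simplices $K$ and set of interior faces $\mathcal F_h$. Diameters are denoted by $h_K$ and $h_e$, and $\omega_K$ is the union of the simplices that meet $K$. We write $\|\cdot\|_\omega$ for the norm of $L^2(\omega)$, omitting $\omega=\Omega$. The operators $D_h^2$, $\Delta_h$ and $F[\cdot]$ act piecewise.

Let $V_h$ be the continuous Lagrange space of degree $p$, and $V_{h,0}:=V_h\cap H^1_0(\Omega)$. Define
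$$
J(v,w):=\sum_{e\in\mathcal F_h}\frac1{h_e}\int_e[\![\partial_nv]\!][\![\partial_nw]\!],\qquad |v|_J^2:=J(v,v),\qquad \|v\|_h^2:=\|D_h^2v\|^2+\sigma|v|_J^2 .
$$
With the operator $I_h$ of Lemma 2.1, set $V_{h,g}:=I_hg+V_{h,0}$. The discrete solution is the function $u_h\in V_{h,g}$ with
$$
a_h(u_h;\varphi):=(F[u_h],\Delta_h\varphi)+\sigma J(u_h,\varphi)=0\qquad\forall\varphi\in V_{h,0}. \tag{2.1}
$$

For $v\in H^2(\Omega)$, let $\Pi_Kv\in\mathbb P_p$ minimise $\|D^2(v-\Pi_Kv)\|_K$, normalised so that $v-\Pi_Kv$ and its gradient have mean zero on $K$. Put $Q_hv|_K:=D^2(v-\Pi_Kv)$, so that $\|Q_hv\|=E(v;\mathcal T_h)$. For vector fields, write $\|w\|_{1,K}:=h_K^{-1}\|w\|_K+\|Dw\|_K$.

Since $\Omega$ is convex, any two simplices containing a point $y$ are joined by a chain of boundedly many simplices, in which consecutive members share a face containing $y$. The constants in Lemmas 2.1 and 2.3 depend only on $\mathcal T_0$ and $p$.

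The first lemma is an $L^1$ version of an argument of Veeser [22], with boundary values as in Scott and Zhang [19]. The use of $L^1$ norms will be essential.

**Lemma 2.1.** *There is a linear map $I_h:H^2(\Omega)\to V_h$ with $I_hH\subset V_{h,0}$ such that, for $K\in\mathcal T_h$ and $e=K\cap K'\in\mathcal F_h$,*
$$
\|D^2(I_hv-\Pi_Kv)\|_{L^\infty(K)}\lesssim h_K^{-d}\|Q_hv\|_{L^1(\omega_K)},\qquad
\|[\![\partial_nI_hv]\!]\|_{L^\infty(e)}\lesssim h_e^{1-d}\|Q_hv\|_{L^1(\omega_K\cup\omega_{K'})}, \tag{2.2}
$$
$$
\|\nabla(v-I_hv)\|_{1,K}\lesssim\|Q_hv\|_{\omega_K},\qquad h_e^{-1/2}\|[\![\partial_nI_hv]\!]\|_e\lesssim\|Q_hv\|_{\omega_K\cup\omega_{K'}}. \tag{2.3}
$$

*Proof:* For a Lagrange node $y\in\Omega$, choose $K\ni y$ and set $I_hv(y):=\Pi_Kv(y)$. For a node $y\in\partial\Omega$, choose a boundary face $e\ni y$ and set $I_hv(y):=\pi_ev(y)$, where $\pi_e$ is the $L^2(e)$ projection onto $\mathbb P_p(e)$. Then $I_hH\subset V_{h,0}$.

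The Poincaré and trace inequalities in $W^{1,1}(K)$ give
$$
h_K^{-1}\|v-\Pi_Kv\|_{L^1(\partial K)}+\|\nabla(v-\Pi_Kv)\|_{L^1(\partial K)}\lesssim\|Q_hv\|_{L^1(K)}.
$$
Neither $v$ nor $\nabla v$ jumps across $e=K\cap K'$. An inverse inequality on $e$ therefore yields
$$
\|\Pi_Kv-\Pi_{K'}v\|_{L^\infty(e)}+h_e\|\nabla(\Pi_Kv-\Pi_{K'}v)\|_{L^\infty(e)}\lesssim h_e^{2-d}\|Q_hv\|_{L^1(K\cup K')}. \tag{2.4}
$$
On a boundary face $e\subset K$, we similarly have
$$\|\pi_ev-\Pi_Kv\|_{L^\infty(e)}\lesssim h_e^{1-d}\|v-\Pi_Kv\|_{L^1(e)}\lesssim h_e^{2-d}\|Q_hv\|_{L^1(K)}.$$
Summing along a chain at each node of $K$, we obtain
$$\|I_hv-\Pi_Kv\|_{L^\infty(K)}\lesssim h_K^{2-d}\|Q_hv\|_{L^1(\omega_K)}.$$
This bound, inverse inequalities and (2.4) imply (2.2). Together with the Cauchy–Schwarz inequality and the Poincaré estimate $\|\nabla(v-\Pi_Kv)\|_{1,K}\lesssim\|Q_hv\|_K$, they also imply (2.3). $\square$

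As in [15], we enrich gradients rather than functions, which avoids $C^1$ elements. Let $H^1_T$ be the space of fields in $H^1(\Omega)^d$ whose tangential trace vanishes. It contains $\nabla H$. The following identity is well known for $d=3$ (cf. [6]); we include a proof for all $d$.

**Lemma 2.2.** *For $w\in H^1_T$, one has $\|\operatorname{sym}Dw\|^2=\|\operatorname{div}w\|^2+\|\operatorname{skew}Dw\|^2$.*

*Proof:* We must show that $B(w,w)=0$, where
$$B(w,z):=\int_\Omega\big(\operatorname{div}w\operatorname{div}z-Dw:Dz^T\big).$$
This form is continuous on $H^1$. Replacing $w$ by $w\min\{1,m/|w|\}$ and letting $m\to\infty$, we may assume that $w$ is bounded. The union of the faces of $\Omega$ of codimension at least two has zero $H^1$ capacity. Using logarithmic cut-off functions, we may therefore assume that $w$ vanishes near this set.

By a partition of unity, it suffices to show $B(w,z)=0$ for $w,z\in H^1_T$ supported in a small ball that meets at most one facet. For compactly supported fields in $H^1(\mathbb R^d)^d$, the integral over $\mathbb R^d$ vanishes, by density and integration by parts. This settles the case of an interior ball. If the ball meets a facet, say in $\{x_d=0\}$, extend the tangential components oddly and the normal components evenly. The extensions are in $H^1(\mathbb R^d)^d$ and the integrand is even in $x_d$, so again $B(w,z)=0$. $\square$

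**Lemma 2.3.** *There is a linear map $\mathcal A:V_{h,0}\to H^1_T$ with*
$$
\|\mathcal Av-\nabla v\|_{1,K}^2\lesssim\sum_{e\in\mathcal F_h,\ e\cap K\ne\emptyset}h_e^{-1}\|[\![\partial_nv]\!]\|_e^2. \tag{2.5}
$$

*Proof:* We define $\mathcal Av$ as a continuous field of piecewise degree $p-1$, through its values at the Lagrange nodes $y$.

- If $y\in\Omega$, take $\nabla v|_K(y)$ for some $K\ni y$.
- If $y$ lies on exactly one facet of $\Omega$, do the same with a simplex $K$ having a boundary face that contains $y$. This vector is normal to the facet.
- If $y$ lies on two or more facets, take $0$.

Then $\mathcal Av\in H^1_T$. The jump of $\nabla v$ across a face is normal to that face. By the chain property, any two of the vectors $\nabla v|_K(y)$, $K\ni y$, thus differ by at most a constant times
$$j_y:=\sum_{e\in\mathcal F_h,\ e\ni y}\|[\![\partial_nv]\!]\|_{L^\infty(e)}.$$
In the third case, two of these vectors are normal to two nonparallel facets, so all of them have length $\lesssim j_y$. In every case, $|\mathcal Av(y)-\nabla v|_K(y)|\lesssim j_y$, and (2.5) follows by scaling. $\square$

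We next define the boundary indicators. Fix one of the two sets
$$\mathcal G=g+H\qquad\text{or}\qquad\mathcal G=\{g\}.$$
Theorem 1.1 refers to the first choice; the second is the explicit version. For a vertex $z$, let $D_z$ be the star of $z$ enlarged by two layers of simplices. Let $\zeta_z$ be the element of least norm in the $L^2(D_z)$ closure of the affine set $\{Q_hv|_{D_z}:v\in\mathcal G\}$, extended by zero. Since $g\in\mathcal G$, orthogonality gives
$$
\operatorname{osc}_h^2:=\sum_z\|\zeta_z\|^2=\sum_z(\zeta_z,Q_hg). \tag{2.6}
$$
If $g=0$, then every $\zeta_z$ vanishes. If $\mathcal G=g+H$, then $\zeta_z=0$ unless $D_z$ meets $\partial\Omega$. In that case both $\zeta_z$ and $V_{h,g}$ depend on $g$ only through its trace. **For $\mathcal G=g+H$ we therefore take $g=u$ in the analysis.**

**Theorem 2.4.** *There is a constant $C_1$, depending only on $\mathcal T_0$ and $p$, such that*
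$$
\|D_h^2(u-v)\|\le\|\Delta_h(u-v)\|+C_1(|v|_J+\operatorname{osc}_h)\qquad\forall v\in V_{h,g}, \tag{2.7}
$$
$$
\|D_h^2v\|\le\|\Delta_hv\|+C_1|v|_J\qquad\forall v\in V_{h,0}. \tag{2.8}
$$

*Proof:* For each vertex $z$, choose any $g_z\in\mathcal G$, and note that $v-I_hg_z\in V_{h,0}$. With the piecewise affine hat functions $\phi_z$, set
$$W_z:=\nabla g_z+\mathcal A(v-I_hg_z),\qquad W:=\sum_z\phi_zW_z.$$
Since $u-g_z\in H$, the field $w:=\nabla u-W$ belongs to $H^1_T$. Moreover,
$$W_z-\nabla v=\nabla(g_z-I_hg_z)+(\mathcal A-\nabla)(v-I_hg_z).$$
By (2.3) and (2.5), the matrix field $Z:=D_h^2v-DW$ satisfies
$$
\|Z\|^2\lesssim\sum_z\sum_{K\ni z}\|W_z-\nabla v\|_{1,K}^2\lesssim|v|_J^2+\sum_z\|Q_hg_z\|_{D_z}^2 .
$$
As $Dw=D_h^2(u-v)+Z$ and $D_h^2(u-v)$ is symmetric, Lemma 2.2 gives
$$\|D_h^2(u-v)\|\le\|\Delta_h(u-v)\|+(2+\sqrt d)\|Z\|.$$
Taking the infimum over each $g_z$ proves (2.7). We used only that $u\in g+H$, so the case $u=g=0$ gives (2.8). $\square$

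By (2.8), $b_h(v,\varphi):=(\Delta_hv,\Delta_h\varphi)+\sigma J(v,\varphi)$ is an inner product on $V_{h,0}$. For $v\in V_h$, define $\Phi v\in V_{h,g}$ by
$$
b_h(\Phi v,\varphi)=(\Delta_hv-F[v],\Delta_h\varphi)\qquad\forall\varphi\in V_{h,0}. \tag{2.9}
$$
This is a discrete form of Campanato's iteration. From now on we assume that
$$
\sigma>\sigma_*:=\frac{\kappa^2C_1^2}{1-\kappa^2}. \tag{2.10}
$$

**Theorem 2.5.** *With $q:=\kappa(1+C_1^2/\sigma)^{1/2}<1$, one has $\|D_h^2(\Phi v-\Phi v')\|\le q\|D_h^2(v-v')\|$. Problem (2.1) has exactly one solution.*

*Proof:* Let $w:=\Phi v-\Phi v'\in V_{h,0}$. By (1.2), $b_h(w,w)^{1/2}\le\kappa\|D_h^2(v-v')\|$. By (2.8), $\|D_h^2w\|^2\le(1+C_1^2/\sigma)\,b_h(w,w)$. This proves the estimate.

The function $\Phi v$ depends only on $D_h^2v$. Banach's theorem, applied in the space $D_h^2V_h$, shows that $\Phi$ has a unique fixed point. The fixed points of $\Phi$ are exactly the solutions of (2.1). $\square$

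## 3 Convergence Analysis

For a partition $\mathcal P$, put $E(\mathcal P)^2:=E(u;\mathcal P)^2+E(g;\mathcal P)^2$. When $\mathcal G=g+H$, this is simply $2E(u;\mathcal P)^2$. We also write
$$G_h:=(|Q_hu|^2+|Q_hg|^2)^{1/2},\qquad E_h:=\|G_h\|=E(\mathcal T_h).$$

### 3.1 A Posteriori Error Analysis

For $v\in V_{h,g}$, define
$$
\eta_K(v)^2:=\|F[v]\|_K^2+\frac12\sum_{e\in\mathcal F_h,\ e\subset K}h_e^{-1}\|[\![\partial_nv]\!]\|_e^2,\qquad \eta(v)^2:=\sum_K\eta_K(v)^2+\operatorname{osc}_h^2 .
$$
The next result extends the reliability estimate of [4] to our setting.

**Theorem 3.1.** *For every $v\in V_{h,g}$, one has $\|u-v\|_h+E_h\lesssim\eta(v)$.*

*Proof:* Since $F[u]=0$, (1.2) gives
$$
|F[v]+\Delta_h(u-v)|\le\kappa|D_h^2(u-v)|. \tag{3.1}
$$
Together with (2.7), this yields
$$(1-\kappa)\|D_h^2(u-v)\|\le\|F[v]\|+C_1(|v|_J+\operatorname{osc}_h).$$
Also, $|u-v|_J=|v|_J$ and $\|Q_hu\|\le\|D_h^2(u-v)\|$. Finally, either $g=u$, or $\mathcal G=\{g\}$ and $\|Q_hg\|\le\operatorname{osc}_h$. $\square$

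### 3.2 A Localised A Priori Error Analysis

We turn the estimator into a measure, so that it can be evaluated on simplices finer than the mesh. For $v\in V_{h,g}$, define $\rho\ge0$ and $\mu$ by
$$
\rho^2:=F[v]^2+\sum_z|\zeta_z|^2+\sum_K\frac{\eta_K(v)^2}{|\omega_K|}\chi_{\omega_K},\qquad \mu(R):=\int_R\rho^2 . \tag{3.2}
$$
Then $\eta(v)^2\le\mu(\Omega)\le2\eta(v)^2$. We call $v\in V_{h,g}$ *$\lambda$-accurate* if
$$|a_h(v;\varphi)|\le\lambda\,\eta(v)\|\varphi\|_h\qquad\forall\varphi\in V_{h,0}.$$
The solution of (2.1) is $0$-accurate.

**Theorem 3.2.** *There exist $\lambda_*>0$ and $\delta\in(0,1)$ such that every $\lambda_*$-accurate $v$ satisfies*
$$
\eta(v)^2\lesssim\int_\Omega\rho\,G_h . \tag{3.3}
$$
*Consequently,*
$$
\|u-v\|_h\lesssim\eta(v)\simeq E_h, \tag{3.4}
$$
*and, for every measurable $R\subset\Omega$,*
$$
\delta E_h^2\le\mu(R)+\int_{\Omega\setminus R}G_h^2 . \tag{3.5}
$$

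*Proof:* Write $r:=F[v]$, $\eta:=\eta(v)$ and
$$X:=-(r,\Delta_h(u-v))+\sigma|v|_J^2.$$
Let $a:=\|\Delta_h(u-v)\|$ and $b:=C_1(|v|_J+\operatorname{osc}_h)$. By (3.1) and (2.7),
$$
\begin{aligned}
-2(r,\Delta_h(u-v))&=\|r\|^2+a^2-\|r+\Delta_h(u-v)\|^2\\
&\ge\|r\|^2+a^2-\kappa^2(a+b)^2\ \ge\ \|r\|^2-\frac{\kappa^2b^2}{1-\kappa^2}.
\end{aligned}
$$
Hence $X\ge\frac12\|r\|^2+(\sigma-\sigma_*)|v|_J^2-\sigma_*\operatorname{osc}_h^2$, and so
$$
\eta^2\lesssim|X|+\operatorname{osc}_h^2. \tag{3.6}
$$
By (2.6), the bound $|\zeta_z|\le\rho$, and the finite overlap of the sets $D_z$, we have $\operatorname{osc}_h^2\lesssim\int_\Omega\rho G_h$.

To estimate $X$, put $\varphi:=v-I_hu\in V_{h,0}$. Then
$$
X=a_h(v;\varphi)-(r,\Delta_h(u-I_hu))+\sigma J(v,I_hu).
$$
Theorem 3.1 and (2.3) give $\|\varphi\|_h\lesssim\eta$. The first term is therefore $\lesssim\lambda_*\eta^2$ in absolute value.

By (2.2), $|D^2(u-I_hu)|\lesssim G_h+|\omega_K|^{-1}\int_{\omega_K}G_h$ a.e. in $K$. It follows that
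$$
\int_K|r\,\Delta(u-I_hu)|\lesssim\int_K|r|G_h+\frac{\eta_K(v)}{|\omega_K|^{1/2}}\int_{\omega_K}G_h\le2\int_{\omega_K}\rho G_h .
$$
Likewise, for $e=K\cap K'$, (2.2) gives
$$
\frac1{h_e}\int_e\big|[\![\partial_nv]\!][\![\partial_nI_hu]\!]\big|\lesssim h_e^{-1/2}\|[\![\partial_nv]\!]\|_e\;h_e^{-d/2}\int_{\omega_K\cup\omega_{K'}}G_h\lesssim\int_{\omega_K\cup\omega_{K'}}\rho G_h .
$$
Summing and inserting the result into (3.6), we find $\eta^2\lesssim\lambda_*\eta^2+\int_\Omega\rho G_h$. For sufficiently small $\lambda_*$, this proves (3.3).

Now split the integral in (3.3) over $R$ and its complement, and use the Cauchy–Schwarz inequality:
$$\eta^2\lesssim\mu(R)^{1/2}E_h+\eta\|G_h\|_{\Omega\setminus R}.$$
By Theorem 3.1, it follows that
$$
\|u-v\|_h+E_h\lesssim\eta\lesssim\mu(R)^{1/2}+\|G_h\|_{\Omega\setminus R}. \tag{3.7}
$$
This gives (3.5), and the choice $R=\emptyset$ gives (3.4). $\square$

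**Remark 3.3.** The cases $R=\emptyset$ and $R=\Omega$ of (3.7) correspond to the a priori and a posteriori estimates of [4]. What we need below is the intermediate case, including sets $R$ that are not unions of elements.

## 4 Iterative Scheme

Every simplex $K$ that can be generated from $\mathcal T_0$ is given a counter $c_K$, initially zero. The counters are never reset. In step $k$, a counter fills at speed $\mu_k(K)$. Once it reaches one, the simplex is marked, and its children use the remaining time.

**Algorithm 1.** $\operatorname{Charge}(K,\tau)$.

1. If $c_K+\tau\mu_k(K)<1$, replace $c_K$ by $c_K+\tau\mu_k(K)$ and return.
2. Otherwise, put $\tau':=\tau-(1-c_K)/\mu_k(K)$. Then set $c_K:=1$, mark $K$, and call $\operatorname{Charge}(K',\tau')$ for both children $K'$ of $K$.

**Algorithm 2.** Adaptive method. Given $\theta\in(0,1]$ and $\beta,\lambda\ge0$, set $\tau_{-1}:=0$. For $k=0,1,2,\dots$:

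1. *Solve:* Compute a $\lambda$-accurate $u_k$ on $\mathcal T_k$.
2. *Estimate:* Stop if $\eta(u_k)=0$. Otherwise, let $\mu_k$ be the measure (3.2) of $u_k$, and set
$$\tau_k:=\max\Big\{\beta\tau_{k-1},\ \frac1{\theta\max_{K\in\mathcal T_k}\mu_k(K)}\Big\}.$$
3. *Mark:* Call $\operatorname{Charge}(K,\tau_k)$ for every $K\in\mathcal T_k$.
4. *Refine:* In order of increasing generation, make a refinement call for each marked simplex that has not yet been bisected. The result is $\mathcal T_{k+1}$.

At the start of step $k$, the elements of $\mathcal T_k$ have counters below one, and their strict descendants have counters equal to zero. Each marked strict descendant of $K\in\mathcal T_k$ therefore consumes time at least $1/\mu_k(K)$, so the recursion terminates.

Every $K\in\mathcal T_k$ with $\mu_k(K)\ge\theta\max_{K'\in\mathcal T_k}\mu_k(K')$ is marked. In particular, $N(\mathcal T_k)\ge k$.

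If the algorithm stops, then $u_k=u$, so we consider only steps with $\eta(u_k)>0$. We write $G_k,E_k$ for $G_h,E_h$ on $\mathcal T_k$; the sequence $E_k$ is nonincreasing. Throughout this section,
$$\lambda\le\lambda_*,\qquad\beta\le\beta_*:=(1-\delta/2)^{-1},$$
and constants may depend on $\theta$.

### 4.1 Instance Optimality

Fix a comparison partition $\mathcal P$. Let $\mathcal P^\circ$ be the set of simplices bisected in forming it. This set has $N(\mathcal P)$ members and contains the ancestors of each member. Any simplex outside $\mathcal P^\circ$ is contained in an element of $\mathcal P$.

The simplices at which the recursion returns in step $k$, through line 1 of Algorithm 1, form a partition $\mathcal P_k$. It refines $\mathcal T_k$ and is refined by $\mathcal T_{k+1}$. Define
$$
R_k:=\bigcup_{K\in\mathcal P_k\cap\mathcal P^\circ}K,\qquad R_k':=\bigcup_{K\in\mathcal T_k\cap\mathcal P^\circ}K .
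$$
Let $\mathcal I$ be the set of steps at which $\tau_k$ equals the second entry of the maximum. Note that $0\in\mathcal I$.

**Lemma 4.1.** *One has*
$$
N(\mathcal T_{n+1})\lesssim S_n:=\sum_{k=0}^n\tau_kE_k^2, \tag{4.1}
$$
$$
\sum_k\tau_k\mu_k(R_k)\le N(\mathcal P),\qquad\sum_{k\in\mathcal I}\tau_k\mu_k(R_k')\le(1+\theta^{-1})N(\mathcal P). \tag{4.2}
$$

*Proof:* Let $t_k(K)$ be the time spent at $K$ in step $k$. It is $\tau$ in line 1 of Algorithm 1, it is $\tau-\tau'$ in line 2, and it is zero if $K$ is not visited. In all cases $c_K$ increases by $t_k(K)\mu_k(K)$.

For almost every $x$, the visited simplices containing $x$ form a chain from $\mathcal T_k$ to $\mathcal P_k$, and
$$\sum_{K\ni x}t_k(K)=\tau_k.$$
Integrating against $\mu_k$, we see that the sum of all counters increases by $\tau_k\mu_k(\Omega)$ in step $k$. By (3.4), this is comparable to $\tau_kE_k^2$. Each marked simplex has counter one, so (B2) gives (4.1).

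For almost every $x\in R_k$, the whole chain belongs to $\mathcal P^\circ$. Hence $\sum_{K\in\mathcal P^\circ}c_K$ increases by at least $\tau_k\mu_k(R_k)$ in step $k$. This sum never exceeds $N(\mathcal P)$, which proves the first bound in (4.2).

For the second, fix $K\in\mathcal P^\circ$ and consider the steps $k\in\mathcal I$ with $K\in\mathcal T_k$. Those in which $K$ is not marked contribute at most one to $\sum\tau_k\mu_k(K)$. There is at most one other step, and it contributes at most $\theta^{-1}$. Summing over $K$ completes the proof. $\square$

**Lemma 4.2.** *For every $k$,*
$$
\delta E_k^2\le\mu_k(R_k')+E(\mathcal P)^2, \tag{4.3}
$$
$$
E_{k+1}^2\le(1-\delta)E_k^2+\mu_k(R_k)+E(\mathcal P)^2. \tag{4.4}
$$

*Proof:* Consider nonoverlapping simplices outside $\mathcal P^\circ$. Restricting the optimal polynomials of $\mathcal P$ to them shows that their squared best approximation errors, for $u$ and $g$ together, sum to at most $E(\mathcal P)^2$. In particular, $\int_{\Omega\setminus R_k'}G_k^2\le E(\mathcal P)^2$. Thus (3.5) gives (4.3).

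Apply the same observation to $\mathcal P_k\setminus\mathcal P^\circ$. On the remaining elements of $\mathcal P_k$, use the optimal polynomials of $\mathcal T_k$. This yields
$$
E_{k+1}^2\le E(\mathcal P_k)^2\le\int_{R_k}G_k^2+E(\mathcal P)^2 .
$$
By (3.5), $\int_{R_k}G_k^2\le(1-\delta)E_k^2+\mu_k(R_k)$, and (4.4) follows. $\square$

**Theorem 4.3.** *There are constants $C_2,c>0$ such that, for all $n$ and all partitions $\mathcal P$,*
$$
S_n\le C_2\Big(N(\mathcal P)+E(\mathcal P)^2\sum_{k=0}^n\tau_k\Big). \tag{4.5}
$$
*Moreover, $\|u-u_n\|_h\lesssim E_n\lesssim E(\mathcal P)$ whenever $N(\mathcal P)\le cN(\mathcal T_n)$.*

*Proof:* For $k\in\mathcal I$, (4.3) gives
$$\tau_kE_k^2\le\delta^{-1}\tau_k\mu_k(R_k')+\delta^{-1}\tau_kE(\mathcal P)^2.$$
For $k\notin\mathcal I$, we have $\tau_k=\beta\tau_{k-1}$. Since $\beta(1-\delta)\le1-\delta/2$ and $\beta\le2$, (4.4) gives
$$\tau_kE_k^2\le(1-\delta/2)\tau_{k-1}E_{k-1}^2+2\tau_{k-1}\mu_{k-1}(R_{k-1})+\tau_kE(\mathcal P)^2.$$
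Summing over $k\le n$ and using (4.2), we obtain
$$
\frac\delta2S_n\le\Big(2+\frac{1+\theta^{-1}}\delta\Big)N(\mathcal P)+\frac1\delta E(\mathcal P)^2\sum_{k=0}^n\tau_k ,
$$
which is (4.5).

Suppose that $E_n^2>2C_2E(\mathcal P)^2$. By monotonicity, the same holds for every $E_k$ with $k\le n$. Then (4.5) implies $0<S_n\le2C_2N(\mathcal P)$. By (4.1), there is a constant $c>0$ such that $cN(\mathcal T_n)<N(\mathcal P)$. The contrapositive, together with (3.4), is the second assertion. $\square$

For $\mathcal G=g+H$, this proves (1.3). Since $N(\mathcal T_n)\ge n$ and $E(\mathcal P)$ can be made arbitrarily small, it also shows that the method converges for all admissible data.

### 4.2 Cumulative Cost and the Nonlinear Solver

For $\lambda>0$ and $k\ge1$, the *Solve* step can be carried out as follows. Starting from $v^0:=u_{k-1}$, compute $v^j:=\Phi v^{j-1}$ on $\mathcal T_k$. Accept $v^j$ as soon as
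$$
\sqrt d\,\|D_h^2(v^j-v^{j-1})\|\le\lambda\,\eta(v^j). \tag{4.6}
$$
The accepted iterate is $\lambda$-accurate, because (2.9) and (1.2) give
$$|a_h(v^j;\varphi)|\le\kappa\|D_h^2(v^j-v^{j-1})\|\,\|\Delta_h\varphi\|.$$
Let $j_k$ be the number of iterations. Each of them is one symmetric positive definite linear system, whose matrix does not depend on $F$.

**Theorem 4.4.** *Let $1<\beta\le\beta_*$ and $s>0$. Suppose that $\min_{N(\mathcal P)\le N}E(\mathcal P)\le M(N+1)^{-s}$ for all $N\ge0$. Then*
$$
E_n\lesssim M\beta^{-ns/(2s+1)},\qquad\sum_{k=0}^n\#\mathcal T_k\lesssim(M/E_n)^{1/s}. \tag{4.7}
$$
*If $\lambda>0$ and the above solver is used, then also $\sum_{k=1}^nj_k\,\#\mathcal T_k\lesssim(M/E_n)^{1/s}$. The constants also depend on $\beta$ and $s$, and in the last bound on $\lambda$.*

*Proof:* Put $m_k:=(\tau_kM^2)^{1/(2s+1)}$. We have $\tau_0\ge1/\mu_0(\Omega)\gtrsim M^{-2}$ and $\tau_{k+1}\ge\beta\tau_k$. Hence
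$$m_0\gtrsim1,\qquad m_{k+1}\ge\beta^{1/(2s+1)}m_k,\qquad\sum_{i\le k}\tau_i\lesssim\tau_k.$$
In (4.5), choose an optimal partition with $N(\mathcal P)\le\lfloor m_k\rfloor$. This gives $S_k\lesssim m_k$. Using (4.1) and $\tau_kE_k^2\le S_k$, we deduce
$$
\#\mathcal T_{k+1}\lesssim m_k\lesssim(M/E_k)^{1/s}. \tag{4.8}
$$
Both bounds in (4.7) now follow from the geometric growth of $m_k$.

Let $u_k^*$ solve (2.1) on $\mathcal T_k$. By (3.4), $\|D_h^2(u_{k-1}-u_k^*)\|\lesssim E_{k-1}$. Theorem 2.5 then gives $\|D_h^2(v^j-v^{j-1})\|\lesssim q^{j-1}E_{k-1}$, while Theorem 3.1 gives $\eta(v^j)\gtrsim E_k$. So (4.6) is reached after
$$j_k\lesssim1+\log(E_{k-1}/E_k)$$
iterations. By (4.8) and $\log x\le s(x^{1/s}-1)$,
$$
\#\mathcal T_k\,\log(E_{k-1}/E_k)\lesssim(M/E_k)^{1/s}-(M/E_{k-1})^{1/s}.
$$
The right-hand sides telescope. Adding (4.7) proves the last assertion. $\square$

Together with (3.4), this gives (1.4) and completes the proof of Theorem 1.1.

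**Remark 4.5 (Other discretisations).** For $\beta=0$ the argument does not use (4.4), and it applies much more widely. Suppose that an elementwise estimator satisfies, for every mesh $\mathcal T$ and every conforming refinement $\mathcal T'$,
$$
\eta_{\mathcal T'}\lesssim\eta_{\mathcal T}\lesssim\eta_{\mathcal T}(\mathcal T\setminus\mathcal T')+\eta_{\mathcal T'}.
$$
The first inequality is quasi-monotonicity. The second follows from the stability and discrete reliability axioms of [5]. Both hold for the standard residual estimator for Poisson's equation, in any dimension and for any degree.

Let $\mu_k$ spread the mass $\eta_{\mathcal T_k}(K)^2$ uniformly over each $K\in\mathcal T_k$. For a mesh $\mathcal P$, take $\mathcal T'$ to be the overlay of $\mathcal T_k$ and $\mathcal P$. Then $\mathcal T_k\setminus\mathcal T'=\mathcal T_k\cap\mathcal P^\circ$, so (4.3) holds with estimators in place of $E$. The proof of Theorem 4.3, with quasi-monotonicity in place of monotonicity, gives $\eta_{\mathcal T_n}\lesssim\eta_{\mathcal P}$ whenever $N(\mathcal P)\le cN(\mathcal T_n)$. This yields instance optimality without coarsening beyond the two-dimensional setting of [8, 14], for a different marking rule.

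## 5 Application to the Monge–Ampère Equation

Let $d=2$, let $f\in C(\overline\Omega)$ be positive, and let $g\in W^{2,\infty}(\Omega)$. Suppose that $u\in W^{2,\infty}(\Omega)$ is uniformly convex, with $\det D^2u=f$ in $\Omega$ and $u=g$ on $\partial\Omega$.

By [4, Theorem 5.2], which builds on a reformulation due to Krylov, there is $\xi\in(0,1/4]$ such that $u$ is the unique solution in $g+H$ of
$$
\sup_{W\in X_\xi}\{-W:D^2u+2(f\det W)^{1/2}\}=0. \tag{5.1}
$$
Here $X_\xi$ is the set of symmetric matrices with trace one and determinant at least $\xi$.

**Corollary 5.1.** *Applied to (5.1) with the unknown $-u$, Algorithm 2 yields approximations of the Monge–Ampère solution for which the conclusions of Theorem 1.1 hold.*

*Proof:* The set $X_\xi$ is compact and consists of positive definite matrices with $|W|^2=1-2\det W\le1-2\xi$. The Cordes condition therefore holds with $1+\varepsilon=(1-2\xi)^{-1}$, and $-u$ solves a problem of the form (1.1). $\square$

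## 6 Failure of the Standard Marking Strategies

It is natural to ask whether Theorem 1.1, or at least rate optimality, holds for the usual marking rules. We show that it does not, even for $\Delta u=f\in L^2(\Omega)$ with $g=0$.

Let $\Omega=(0,1)^2$, and let $\mathcal T_0$ consist of two triangles whose common hypotenuse is their refinement edge. Here $\kappa=0$, so any $\sigma>0$ is admissible. The degree $p\ge2$ is arbitrary, and (2.1) is solved exactly. As in [4], the squared indicators are $\|\Delta u_h-f\|_K^2$ and $h_e^{-1}\|[\![\partial_nu_h]\!]\|_e^2$. The proof is the same if they are combined into $\eta_K^2$.

A *run* for $u\in H$ is a sequence of meshes obtained as follows. In each step, a nonempty set of indicators is marked. The corresponding triangles are bisected once, and conformity is restored. The marked squared indicators obey one fixed rule from the following two, with ties broken arbitrarily.

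- **(M)** Maximum marking, with $\theta\in(0,1]$. Each marked value is at least $\theta$ times the largest value.
- **(D)** Dörfler marking, with $\theta\in(0,1)$. No unmarked value exceeds a marked one. The marked values sum to at least $\theta$ times the total, and to at most $\theta$ times the total once the smallest of them is removed.

Algorithm 2 of [4] obeys a rule of type (M). Constants in this section may depend on $\theta$ and $s$.

**Theorem 6.1.** *Fix either rule, and let $s>0$. There exists $u\in H$ with $\sup_N(N+1)^s\mathcal E_N(u)<\infty$ such that every run satisfies*
$$
\sup_k\,(\#\mathcal T_k)^r\|u-u_k\|_h=\infty\qquad\text{for all }r>s\,\frac{2s+1}{2s+2}.
$$

We build $u$ from functions that the discrete problem cannot see. For every triangle $K$ generated by bisection, there is $b_K\in H^2_0(K)$ with
$$
\|D^2b_K\|=\|\Delta b_K\|=1,\qquad\int_K\psi\,\Delta b_K=0\quad\forall\psi\in\mathbb P_{p-2}, \tag{6.1}
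$$
which is piecewise quadratic on the descendants of $K$ a fixed number of generations below it.

To see this, note that the uniform meshes of odd generation are square grids with both diagonals. They carry the compactly supported $C^1$ piecewise quadratic element of Zwart [23]. Take more than $\dim\mathbb P_{p-2}$ such elements, with disjoint supports inside one initial triangle. A nontrivial combination satisfies the moment conditions. Transfer it to $K$ by similarity, and normalise.

Fix two triangles $U,U'$ of the same generation, at positive distance from each other. For large $\ell$, let $N\simeq2^\ell$ be the number of triangles of generation $\ell$ in $U$. We call these the *background* and give each of them weight one. Put $\nu:=1/(2s+1)$ and $n:=\lceil N^\nu\rceil$.

We also choose *spikes*. These are triangles of generation $L$, lying in distinct triangles of generation $\ell$ in $U'$.

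- For (M), take $L:=\lceil N^{1+\nu}\rceil$ and one spike of weight $2/\theta$.
- For (D), take $L:=2^{\ell+2}$, with $2n$ spikes of weight $2$ and one spike of weight $m$, where $m+2n=\theta(N+m+4n)$. For large $\ell$, we have $m\simeq N$ and $m\ge2$.

Denoting the weights by $a_K$, set
$$
t_\ell:=N^{-s-1/2}\sum_Ka_K^{1/2}b_K,
$$
where the sum runs over the background and the spikes. Then, for a constant $C$,
$$
\|D^2t_\ell\|\simeq N^{-s},\qquad\mathcal E_{CN}(t_\ell)\lesssim N^{-s(1+\nu)},\qquad\mathcal E_{CN^{1+\nu}}(t_\ell)=0. \tag{6.2}
$$
Indeed, $O(N)$ bisections resolve the background and, in case (D), the spike of weight $m$. The remaining weight is $O(N^\nu)$, and $\nu-2s-1=-2s(1+\nu)$. Each remaining spike is resolved by $O(L)$ bisections.

**Lemma 6.2.** *Let $w\in H$ and $k_0\in\mathbb N$, and let $\ell$ be sufficiently large. Suppose that, in a run for $w+t_\ell$, the function $w$ belongs to the finite element space on $\mathcal T_{k_0}$. Then $u_L=w$ and $\#\mathcal T_L\gtrsim N^{1+\nu}$.*

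*Proof:* By (B3), all triangles of $\mathcal T_k$ have generation at most $k$. So no spike has been bisected in $\mathcal T_L$. We show by induction that no background triangle has been bisected in $\mathcal T_k$, for $k_0\le k\le L$. For $k=k_0$, this holds as soon as $\ell>k_0$.

Assume that it holds for $k$. By (6.1), $\Delta t_\ell$ is orthogonal to $\Delta_h\varphi$ for every test function $\varphi$, and so $u_k=w$. The edge indicators vanish. Up to the common factor $N^{-2s-1}$, the squared indicator of a triangle is the total weight it contains.

We claim that every marked indicator has weight at least $2$. For (M), this follows from the weight of the spike. For (D), suppose that the smallest marked weight is below $2$. Then all triangles containing spikes are marked in addition to it. Their total weight is at least $m+4n>\theta(N+m+4n)$, which contradicts (D).

It follows that no edge is marked, and that a marked triangle of generation at least $\ell$ lies in $U'$ and contains exactly one spike. By (B3), bisecting a background triangle would require such a marked triangle within distance $O(2^{-\ell/2})$ of $U$. This is impossible for large $\ell$. The induction is complete, and $u_L=w$.

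For (M), we have $\#\mathcal T_L\ge L\ge N^{1+\nu}$. For (D), fewer than $2^{\ell+1}$ triangles have generation below $\ell$, and each is marked at most once. Hence at least $2^{\ell+1}-k_0$ of the steps $k\in[k_0,L)$ mark only triangles of generation at least $\ell$. To reach the weight $m+2n$, each such step marks at least $n$ triangles. Therefore $\#\mathcal T_L\ge(2^{\ell+1}-k_0)n\gtrsim N^{1+\nu}$. $\square$

*Proof of Theorem 6.1:* For fixed $L$, only finitely many sequences of $L$ markings are possible. On a fixed mesh, the discrete solution and the indicators depend continuously on $u\in H$. Both marking rules are closed conditions. We conclude:

$(*)$ If $u'$ is sufficiently close to $u$ in $H$, then the first $L$ steps of any run for $u'$ are the first $L$ steps of a run for $u$.

Choose $r_j\downarrow s/(1+\nu)=s(2s+1)/(2s+2)$, with each $r_j$ strictly above the limit. We construct $w_0:=0$ and $w_j:=w_{j-1}+t_{\ell_j}$ inductively, and write $N_j,L_j$ for the parameters of $t_{\ell_j}$.

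The function $w_{j-1}$ is piecewise quadratic on some partition. It therefore fails to be in $\mathbb P_p$ on only finitely many of the triangles generated by bisection. So there is $\epsilon>0$ with $E(w_{j-1};\mathcal T)\ge2\epsilon$ whenever $w_{j-1}$ is not a finite element function on $\mathcal T$.

Choose $k_0$ with $k_0^{r_j}\epsilon>j$. Then take $\ell_j$ large, so that in particular $\|D^2t_{\ell_j}\|\le\epsilon$ and $L_j\ge k_0$. In a run for $w_j$ there are two possibilities.

- The function $w_{j-1}$ is not a finite element function on $\mathcal T_{k_0}$. Then the error at step $k_0$ is at least $\epsilon$, and $\#\mathcal T_{k_0}\ge k_0$.
- Lemma 6.2 applies. Then $(\#\mathcal T_{L_j})^{r_j}\|w_j-u_{L_j}\|_h\gtrsim N_j^{r_j(1+\nu)-s}$, and the right-hand side tends to infinity with $\ell_j$.

Thus, for large $\ell_j$, every run for $u=w_j$ satisfies
$$
\max_{k\le L_j}\,(\#\mathcal T_k)^{r_j}\|u-u_k\|_h>j. \tag{6.3}
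$$
By $(*)$ and continuity, (6.3) persists for all $u$ in a neighbourhood of $w_j$. Choose the successive $\ell_j$ so large that $u:=\lim_jw_j$ lies in all these neighbourhoods, and that $N_{j+1}\ge2N_j^{1+\nu}$. Then (6.3) holds for every $j$, which proves the asserted divergence.

It remains to estimate $\mathcal E_B(u)$ for a budget of $B$ bisections. Overlay the partitions from (6.2), and enlarge $C$ if necessary. For $B\ge CN_{j-1}^{1+\nu}$, we can resolve $w_{j-1}$ exactly, and so $\mathcal E_B(u)\lesssim N_j^{-s}$. For $B\ge CN_j$, we obtain
$$\mathcal E_B(u)\lesssim N_j^{-s(1+\nu)}+N_{j+1}^{-s}\lesssim N_j^{-s(1+\nu)}.$$
Use the first bound on $[CN_{j-1}^{1+\nu},CN_j]$ and the second on $[CN_j,CN_j^{1+\nu}]$. This gives $\mathcal E_B(u)\lesssim B^{-s}$ for all large $B$. $\square$

**Remark 6.3 (Smooth data).** Smoothness of $f$ does not restore (1.3) for these rules. Apply Lemma 6.2 with $w=0$. Every run for $t_\ell$ reaches $\gtrsim N^{1+\nu}$ elements with error $\simeq N^{-s}$, whereas $\mathcal E_{CN}(t_\ell)\lesssim N^{-s(1+\nu)}$. By $(*)$, the same holds for a sufficiently close mollification of $t_\ell$ in $C_c^\infty(\Omega)$. Letting $\ell\to\infty$ rules out any constants $c,C$ independent of the data.

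## 7 Concluding Remarks

Under the Cordes condition alone, the $C^0$ interior penalty method can be driven so that it competes with every bisection partition of comparable size. It also attains optimal rates with respect to the total size of all linear systems solved after the initial mesh. The maximum and Dörfler strategies have neither property in general.

Some questions remain. The cumulative bound requires $\beta$ close to one, and we have not optimised $\beta_*$. Turning Theorem 4.4 into an operation count would require a linear complexity solver for $b_h$ and assumptions on the evaluation of the data. Finally, the right-hand side in Theorem 6.1 is unbounded, so that theorem does not determine the asymptotic rate of the standard strategies for a fixed problem with continuous data.

## References

[1] P. Binev, Tree approximation for $hp$-adaptivity, *SIAM J. Numer. Anal.* 56 (2018).

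[2] P. Binev, W. Dahmen, R. DeVore, Adaptive finite element methods with convergence rates, *Numer. Math.* 97 (2004).

[3] P. Binev, R. DeVore, Fast computation in adaptive tree approximation, *Numer. Math.* 97 (2004).

[4] S. C. Brenner, E. L. Kawecki, Adaptive $C^0$ interior penalty methods for Hamilton–Jacobi–Bellman equations with Cordes coefficients, arXiv:1911.05407.

[5] C. Carstensen, M. Feischl, M. Page, D. Praetorius, Axioms of adaptivity, *Comput. Math. Appl.* 67 (2014).

[6] M. Costabel, M. Dauge, Maxwell and Lamé eigenvalues on polyhedra, *Math. Methods Appl. Sci.* 22 (1999).

[7] W. Dahmen, Convergence of adaptive least squares finite element methods, arXiv:2611.10278.

[8] L. Diening, C. Kreuzer, R. Stevenson, Instance optimality of the adaptive maximum strategy, *Found. Comput. Math.* 16 (2016).

[9] L. Diening, J. Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719.

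[10] M. Feischl, B. Gräßle, D. Niederkofler, Instance optimality of a space-time adaptive Radau method, arXiv:2611.40978.

[11] D. Gallistl, Variational formulation and numerical analysis of linear elliptic equations in nondivergence form with Cordes coefficients, *SIAM J. Numer. Anal.* 55 (2017).

[12] D. Gallistl, E. Süli, Mixed finite element approximation of the Hamilton–Jacobi–Bellman equation with Cordes coefficients, *SIAM J. Numer. Anal.* 57 (2019).

[13] G. Gantner, A. Haberl, D. Praetorius, B. Stiftner, Rate optimal adaptive FEM with inexact solver for nonlinear operators, *IMA J. Numer. Anal.* 38 (2018). (The stopping rule and the logarithmic iteration count of Section 4.2 follow this work.)

[14] M. Innerberger, D. Praetorius, Instance-optimal goal-oriented adaptivity, *Comput. Methods Appl. Math.* 21 (2021).

[15] E. L. Kawecki, I. Smears, Unified analysis of discontinuous Galerkin and $C^0$-interior penalty finite element methods for Hamilton–Jacobi–Bellman and Isaacs equations, *ESAIM Math. Model. Numer. Anal.* 55 (2021).

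[16] E. L. Kawecki, I. Smears, Convergence of adaptive discontinuous Galerkin and $C^0$-interior penalty finite element methods for Hamilton–Jacobi–Bellman and Isaacs equations, *Found. Comput. Math.* 22 (2022).

[17] Y. Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387.

[18] M. Neilan, M. Wu, Discrete Miranda–Talenti estimates and applications to linear and nonlinear PDEs, *J. Comput. Appl. Math.* 356 (2019).

[19] L. R. Scott, S. Zhang, Finite element interpolation of nonsmooth functions satisfying boundary conditions, *Math. Comp.* 54 (1990).

[20] I. Smears, E. Süli, Discontinuous Galerkin finite element approximation of Hamilton–Jacobi–Bellman equations with Cordes coefficients, *SIAM J. Numer. Anal.* 52 (2014).

[21] R. Stevenson, The completion of locally refined simplicial partitions created by bisection, *Math. Comp.* 77 (2008).

[22] A. Veeser, Approximating gradients with continuous piecewise polynomial functions, *Found. Comput. Math.* 16 (2016).

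[23] P. B. Zwart, Multivariate splines with nondegenerate partitions, *SIAM J. Numer. Anal.* 10 (1973).
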